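\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Cobf}{\mathrm{Cobf}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Diff}{Diff}
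\DeclareMathOperator{\Germ}{Germ}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{The Homotopy Type of the $K$-Theory of Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite group $G$, we determine the homotopy type of the scissors congruence $K$-theory of compact smooth $G$-manifolds. It is the homotopy fiber of a map from a free infinite loop space, which records boundaries, to the fixed points of the infinite loop space of a Thom spectrum over an equivariant Haefliger space. We also show that the topologized form of this $K$-theory is the loop space of the cobordism category with free boundaries, which answers a question of Merling, Raptis and Semikina.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Fix a finite group $G$ and a dimension $d\geq 1$. The ways of cutting compact smooth $d$-dimensional $G$-manifolds along closed hypersurfaces are encoded in an infinite loop space $K^\square(\cM_d^G)$, their scissors congruence $K$-theory. It was defined in \cite{HMMRS} for trivial $G$ and in \cite{MNSSW} in general. Its group of components is the version with boundary of the cut-and-paste group of \cite{KKNO}. Beyond $\pi_0$, elements of $\pi_1$ are detected by the Kervaire semicharacteristic in \cite{MRS}, and the space is realized as the fixed points of a genuine $G$-spectrum in \cite{CC}. To our knowledge its homotopy type was unknown, even for trivial $G$.

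Our main result identifies this homotopy type. Every statement has an unoriented and an oriented reading; in the second, all actions and embeddings preserve orientations. Let $N$ run through the closed $(d-1)$-dimensional $G$-manifolds with $N/G$ non-empty and connected, up to diffeomorphism. Write $\Germ^G(N)$ for the discrete group of germs along $N\times 0$ of equivariant diffeomorphisms of $N\times(-\infty,0]$, and $Q_+=\Omega^\infty\Sigma^\infty_+$.

\begin{thm}\label{thm:main}
There is a homotopy fiber sequence
\[
K^\square(\cM_d^G)\longrightarrow Q_+\Big(\coprod_N B\Germ^G(N)\Big)\longrightarrow \big(\Omega^{\infty-1}MT\Gamma_d\big)^G .
\]
\end{thm}

Here $MT\Gamma_d$ is the genuine $G$-spectrum of Definition~\ref{def:MT}. Its underlying spectrum is the Thom spectrum of the inverse of the normal bundle over $B\Gamma_d$, Haefliger's classifying space for foliations of codimension $d$. Foliations appear because the definition of $K^\square$ uses discrete sets of embeddings.

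Merling, Raptis and Semikina \cite{MRS} define a topologized variant $K^\square_\Delta$, and a map to it from $\Omega B\Cobf_d$. Here $\Cobf_d$ is the cobordism category whose objects are closed manifolds and whose morphisms may have extra, ``free'', boundary components. They prove that for oriented manifolds the map is bijective on $\pi_0$. They ask whether it is a weak equivalence, and whether the same holds for parametrized tangential structures. We show that it is.

\begin{thm}\label{thm:top}
The map $\Omega B\Cobf_d\to K^\square_\Delta$ is a weak equivalence for every parametrized tangential structure, and also for $G$-manifolds. For $G$-manifolds there is a homotopy fiber sequence
\[
K^\square_\Delta(\cM_d^G)\longrightarrow Q_+\Big(\coprod_N B\Diff^G(N)\Big)\longrightarrow \big(\Omega^{\infty-1}MTO_d\big)^G ,
\]
where $MTO_d$ is the equivariant Thom spectrum of \cite{GS}, replaced by $MTSO_d$ in the oriented case.
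\end{thm}

These theorems allow explicit calculations. For oriented manifolds without group action we find
\[
\pi_1K^\square(\cM_1)\cong\Z/2\oplus\R^2,\qquad K^\square_\Delta(\cM_2)\simeq\Omega^\infty MTSO_2\times Q_+(\mathbf{C}P^\infty).
\]
We also express all rational homotopy groups of $K^\square_\Delta(\cM_3)$ through the homology of moduli spaces of surfaces.

The proof of Theorem~\ref{thm:main} has two steps. The first is categorical. It reduces the problem to a cobordism category of $G$-manifolds whose diffeomorphisms are discrete. The second computes the classifying space of this category by the method of Galatius and Sz\H ucs \cite{GS}. We exhibit it as the fixed points of a $G$-space of manifolds, and prove that manifolds lying over subsets of a representation $V$ form a homotopy sheaf. Comparing the unit disc of $V$ with its unit sphere then deloops the space by $V$. This comparison originates with Segal and was developed in \cite{Shi,Blu}.

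In \cite{GS} the sheaf property is proved by isotopies of embedded manifolds and bar constructions on monoids. With discrete diffeomorphisms, even gluing on a cylinder is not evidently a homotopy equivalence. We show that it is a homology equivalence, and use equivariant surgery to extend this to all cobordisms. Homological arguments of this type go back to Mather, Thurston \cite{Thu} and Segal \cite{Seg78}, and for cobordism categories to Tillmann \cite{Til}. For trivial $G$, the outcome of the second step is what the Mather--Thurston theorem and \cite{GMTW} lead one to expect, and the spectrum occurs in Nariman's work on flat surface bundles \cite{Nar}. The first step is close in spirit to the $S_\bullet$-construction of \cite{CS}.

Section~\ref{sec:defs} contains the definitions and reduces Theorem~\ref{thm:main} to four propositions, which are proved in Sections~\ref{sec:classifying}, \ref{sec:deloop} and~\ref{sec:thom}. Theorem~\ref{thm:top} is proved in Section~\ref{sec:bundles}, and the calculations are in Section~\ref{sec:examples}.

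\section{Definitions}\label{sec:defs}

Spaces are compactly generated and base points are non-degenerate. An equivariant equivalence is a $G$-map which is a weak equivalence on $H$-fixed points for all $H\leq G$. We write $\inte M=M\setminus\partial M$.

\subsection{Squares of manifolds}

An embedding $M\subset M'$ of compact $d$-manifolds is an \emph{SK-embedding} if every component of $\partial M$ either is a component of $\partial M'$ or lies in $\inte M'$. We call the component \emph{kept} in the first case and \emph{covered} in the second. The remaining components of $\partial M'$ are \emph{new}.

\begin{defn}
The double category $\cM=\cM_d^G$ has compact $d$-dimensional $G$-manifolds as objects. Its horizontal and vertical morphisms are the equivariant SK-embeddings. Its squares are the commutative squares which are pushouts of spaces.
\end{defn}

A square is thus a decomposition $M_{11}=M_{10}\cup M_{01}$ with $M_{00}=M_{10}\cap M_{01}$. The complements $\overline{M_{10}\setminus M_{00}}$ and $\overline{M_{01}\setminus M_{00}}$ are disjoint, since a boundary component can be covered from only one side.

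For a double category $\cA$, let $B\cA$ be the realization of the bisimplicial set of $p\times q$ grids of squares. By definition \cite{HMMRS,MNSSW},
\[
K^\square(\cM)=\Omega_\varnothing B\cM .
\]
Let $\cA_p$ be the category whose objects are strings of $p$ horizontal morphisms and whose morphisms are ladders of squares. Define $\cA^q$ in the same way from vertical strings. Then
\[
B\cA=|[p]\mapsto B\cA_p|=|[q]\mapsto B\cA^q|.
\]
In all our examples, the sets of grids may be replaced by the groupoids of grids and their isomorphisms without changing $B\cA$ up to weak equivalence. The reason is that the category of chains of $r$ isomorphisms in $\cA_p$ is equivalent to $\cA_p$.

\begin{defn}\label{def:C}
An object of the double category $\cC^f$ is an object of $\cM$ with an invariant labelling of some of its boundary components by $+$ or $-$. A horizontal morphism is a morphism of $\cM$ such that
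\begin{enumerate}
\item a kept component retains its label, or its lack of one;
\item every covered component is labelled $+$;
\item no new component is labelled $-$.
\end{enumerate}
Vertical morphisms are defined by interchanging the signs, and squares are as in $\cM$. Let $\cC\subset\cC^f$ be the full double subcategory on the objects with no unlabelled boundary component.
\end{defn}

An object of $\cC$ is a cobordism from $\partial_-M$ to $\partial_+M$. Horizontal morphisms extend it forwards and vertical morphisms extend it backwards. So $B\cC$ plays the role of the classifying space of the cobordism category with discrete diffeomorphisms.

\subsection{Spaces of manifolds}

A \emph{thickened manifold} is a compact codimension zero submanifold $K$ of a $d$-manifold $\hat K$ without boundary. A morphism $K\to K'$ is a germ along $K$ of an open embedding into $\hat K'$ which restricts to an SK-embedding of $K$ in $K'$.

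Fix a $G$-set $\mathcal U$ containing continuum many orbits of each type. Let $\cE$ be the discrete category of thickened manifolds, without group action, for which the underlying set of $\hat K$ is a subset of $\mathcal U$. The group $G$ acts on $\cE$ by transport of structure. The fixed category $\cE^H$ is equivalent to the category of all thickened $H$-manifolds and equivariant morphisms.

\begin{defn}
For a pair of $G$-spaces $(Y,A)$, let $\cQ(Y,A)$ be the topological category whose objects are pairs $(K,f)$ with $K\in\cE$ and $f\colon(K,\partial K)\to(Y,A)$. A morphism $(K,f)\to(K',f')$ is a morphism $K\to K'$ with $f'|_K=f$ and $f'(K'\setminus\inte K)\subset A$. The topology is such that
\begin{equation}\label{eq:nerve}
N_p\cQ(Y,A)=\coprod_{K_0\to\dots\to K_p}\Map\big((K_p,K_p\setminus\inte K_0),(Y,A)\big).
\end{equation}
The group $G$ acts by conjugation. For a based $G$-space $Y$, set
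\[
\cD(Y)=B\cQ(Y,*)/B\cQ(*,*).
\]
\end{defn}

The $H$-fixed points of $B\cQ(Y,A)$ are $B\cQ^H(Y,A)$, where $\cQ^H$ is defined using $H$-manifolds and equivariant maps. The space $B\cQ(A,A)$ is equivariantly contractible, since the empty manifold is initial. In particular $B\cQ(Y,*)\to\cD(Y)$ is an equivariant equivalence.

The space $\cD(Y)$ is the based homotopy colimit over $K\in\cE$ of $\Map_*(K/\partial K,Y)$. It therefore has natural equivariant maps $Z\wedge\cD(Y)\to\cD(Z\wedge Y)$. These make $V\mapsto\cD(S^V)$ an orthogonal $G$-spectrum, which we call $\mathbf D$.

\subsection{The orthogonal $G$-spectrum $MT\Gamma_d$}

Let $\mathcal J(\R^d,V)$ be the one-point compactification of the space of pairs $(\lambda,v)$, where $\lambda\colon\R^d\to V$ is a linear isometric embedding and $v$ is orthogonal to its image.

\begin{defn}\label{def:MT}
Let $\Theta$ be the $(G\times O(d))$-space $\hocolim_{K\in\cE}\Emb(\R^d,\inte K)$. Here $\Emb$ denotes all smooth embeddings, regardless of orientation, in the weak $C^\infty$ topology. Set
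\[
MT\Gamma_d(V)=\Theta_+\wedge_{O(d)}\mathcal J(\R^d,V).
\]
\end{defn}

This is the Thom spectrum of the inverse of the canonical $d$-plane bundle over $\Theta/O(d)$. Lemma~\ref{lem:haefliger} identifies the fixed points of this base with Haefliger spaces.

\subsection{Proof of the main theorem}

Theorem~\ref{thm:main} rests on four statements.

\begin{proposition}\label{prop:fiber}
The forgetful map $B\cC^f\to B\cM$ is a weak equivalence, and there is a homotopy fiber sequence
\[
K^\square(\cM)\to Q_+\Big(\coprod_N B\Germ^G(N)\Big)\to B\cC.
\]
\end{proposition}

\begin{proposition}\label{prop:first}
There is a weak equivalence $B\cC\simeq\cD(S^1)^G$.
\end{proposition}

\begin{proposition}\label{prop:deloop}
For every orthogonal $G$-representation $V$, the structure map $\cD(S^1)\to\Omega^V\cD(S^V\wedge S^1)$ is an equivariant equivalence.
\end{proposition}

\begin{proposition}\label{prop:thom}
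There is a stable equivalence of genuine $G$-spectra $MT\Gamma_d\to\mathbf D$.
\end{proposition}

Let $V$ exhaust a complete $G$-universe. The last three propositions then give the following.

\begin{thm}\label{thm:flat}
There is a weak equivalence $B\cC\simeq(\Omega^{\infty-1}MT\Gamma_d)^G$. \qed
\end{thm}

Together with Proposition~\ref{prop:fiber}, this proves Theorem~\ref{thm:main}.

\section{The classifying spaces of the double categories}\label{sec:classifying}

We prove Propositions~\ref{prop:fiber} and~\ref{prop:first}. The main tool is Quillen's Theorem A \cite{Qui}: a functor $u$ is a weak equivalence if every comma category $u/b$ is contractible. In most applications below, $u/b$ is a preorder in which every finite set has a lower bound.

\subsection{Collars}\label{sec:collars}

The lower bounds all come from one construction. Let $M_0\subset\dots\subset M_p$ be a string in $\cM$. Let $N$ be an invariant union of components of $\partial M_0$ which includes all those covered in $M_p$. Choose an invariant collar $N\times[0,1]\subset M_0$ and put
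\[
M_i(N,\epsilon)=(N\times[0,\epsilon])\cup\overline{M_i\setminus M_0}.
\]
The boundary of this manifold consists of the \emph{inner end} $N\times\epsilon$ and of those components of $\partial M_i$ which lie in $N$ or are new relative to $M_0$.

Suppose that $L_\bullet\to M_\bullet$ is a ladder with $N\subset L_0$. Then $L_i=L_0\cup\overline{M_i\setminus M_0}$, and $L_0$ is a neighborhood of $N$ in $M_0$. Hence for all small $\epsilon$ there is a ladder
\begin{equation}\label{eq:lower}
M_\bullet(N,\epsilon)\to L_\bullet
\end{equation}
in which the inner end is covered and all other boundary components are kept. Note that $L_0$ automatically contains the components of $\partial M_0$ covered in $M_p$.

\begin{lemma}\label{lem:free}
The forgetful map $B\cC^f\to B\cM$ is a weak equivalence.
\end{lemma}

\begin{proof}
We forget one label at a time. Let $\cC^-$ be the double category of manifolds with some boundary components labelled $-$, and with the following morphisms. In both directions, kept components retain their label or lack of one. In a horizontal morphism, no covered or new component is labelled. In a vertical morphism, every covered component is labelled. The forgetful map factors as $\cC^f\to\cC^-\to\cM$.

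We first apply Theorem A to $\cC^-_p\to\cM_p$. Given $M_\bullet$, let $N$ consist of the components of $\partial M_0$ covered in $M_p$. Label the inner end of $M_\bullet(N,\epsilon)$ by $-$, and label nothing else. Let $L_\bullet$ be any object of the comma category. A component kept in \eqref{eq:lower} is covered or new at some stage of the horizontal string $L_\bullet$, so it is unlabelled there too. Thus \eqref{eq:lower} is a morphism of $\cC^-_p$. For small $\epsilon$ this gives a lower bound for any finite set of objects.

Next we apply Theorem A to $(\cC^f)^q\to(\cC^-)^q$. Given a vertical string $M_\bullet$, let $N=\partial_-M_0$. Label the inner end of $M_\bullet(N,\epsilon)$ by $+$, and label the other components as in $M_\bullet$. Let $L_\bullet$ be an object of the comma category. Horizontal morphisms preserve $\partial_-$, so $\partial_-L_i=\partial_-M_i$. In particular $N\subset L_0$, and no component which is new in \eqref{eq:lower} is labelled $-$. A component kept in \eqref{eq:lower} lies in $N$ or is new at some stage of the vertical string $L_\bullet$. It is therefore not labelled $+$ in $L_\bullet$, and carries the same label as in $M_\bullet$. So \eqref{eq:lower} is a morphism of $(\cC^f)^q$, and again finite sets have lower bounds.
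\end{proof}

\subsection{The fiber sequence}\label{sec:fiber}

Disjoint union makes $\cC_p$ and $\cM_p$ symmetric monoidal. Write $\KK$ for the associated connective spectrum \cite{Seg74}, and $\KK\cC$, $\KK\cM$ for the realizations in $p$. The degeneracies give a square, natural in $[p]$,
\begin{equation}\label{eq:square}
\begin{tikzcd}
\KK\cC_0\ar[r]\ar[d]&\KK\cC_p\ar[d]\\
\KK\cM_0\ar[r]&\KK\cM_p.
\end{tikzcd}
\end{equation}
Its lower left corner is contractible, because $\cM_0$ has an initial object.

\begin{lemma}\label{lem:pushout}
The square \eqref{eq:square} is a homotopy pushout.
\end{lemma}

\begin{proof}
For $M_\bullet\in\cC_p$, write $\partial_+M_0=N'\sqcup N''$, where $N'$ is kept in $M_p$ and $N''$ is covered. Let $\cC_p^\circ$ be the full subcategory on which $N'$ is empty. In $\cC_p^\circ$, a boundary component is labelled $+$ exactly when it lies in $\overline{M_p\setminus M_0}$. Every string in $\cM_p$ has one such labelling. Every ladder respects these labellings, since horizontal and vertical complements are disjoint. So $\cC_p^\circ\to\cM_p$ is an isomorphism.

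It remains to show that disjoint union $\cC_0\times\cC_p^\circ\to\cC_p$ is a weak equivalence. An object of the comma category over $M_\bullet$ is a ladder $L'\sqcup L''_\bullet\to M_\bullet$, with $L'$ a constant string. Vertical morphisms preserve $\partial_+$, so $\partial_+L'=N'$ and $\partial_+L''_0=N''$. The pairs
\[
\big(N'\times[0,\epsilon],\;M_\bullet(N'',\epsilon)\big),
\]
with inner ends labelled $-$, are lower bounds for finite sets of such objects.
\end{proof}

\begin{lemma}\label{lem:objects}
We have $\KK\cC_0\simeq\Sigma^\infty_+\coprod_NB\Germ^G(N)$, and the monoid $\pi_0B\cC$ is a group.
\end{lemma}

\begin{proof}
Sending $M$ to its germ along $\partial_+M$ is a functor from $\cC_0$ to the groupoid of germs of $G$-manifolds along compact boundaries. Its comma categories are cofiltered: two manifolds with identified germs contain a common collar, and two embeddings with the same germ agree on a smaller collar. Splitting a boundary into orbits of components shows that this groupoid is the free symmetric monoidal groupoid on the groups $\Germ^G(N)$. The first claim follows from the Barratt--Priddy--Quillen theorem \cite{Seg74}.

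For the second claim, an object $M$ receives a vertical morphism from a collar $P\times[0,3]$ of $\partial_+M=P\times 3$, and so also from $P\times[2,3]$. Now label both ends of $P\times[0,3]$ by $+$. The result receives a horizontal morphism from $\varnothing$ and a vertical morphism from $(P\times[0,1])\sqcup(P\times[2,3])$. Thus $P\times[0,1]$ represents an inverse of $M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fiber}]
The first statement is Lemma~\ref{lem:free}. Realizing \eqref{eq:square} gives a cofiber sequence of spectra
\begin{equation}\label{eq:cofiber}
\KK\cC_0\to\KK\cC\to\KK\cM.
\end{equation}
Since $B\cC$ is grouplike and $B\cM$ is connected, they are the infinite loop spaces of $\KK\cC$ and $\KK\cM$. Rotate the sequence and apply $\Omega^\infty$.
\end{proof}

\subsection{Excision}

We use the following form of \cite[Theorem A.3.1]{Lur}, obtained by applying that theorem to the category of simplices of the nerve of $\mathcal I$.

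\begin{lemma}\label{lem:cover}
Let $\mathcal I$ be a small category, and let $O_i$ be open subsets of a space $X$ indexed by its objects. Suppose that for every $x\in X$ the full subcategory $\{i\mid x\in O_i\}$ is contractible. Then
\[
\Big|[p]\mapsto\coprod_{i_0\to\dots\to i_p}O_{i_0}\cap\dots\cap O_{i_p}\Big|\longrightarrow X
\]
is a weak equivalence. \qed
\end{lemma}

\begin{lemma}\label{lem:excision}
The functor $B\cQ$ preserves equivariant equivalences of pairs. If $A\subset Y$ is a $G$-cofibration, then $B\cQ(Y,A)\to\cD(Y/A)$ is an equivariant equivalence.
\end{lemma}

\begin{proof}
Since $G$ is arbitrary, it suffices to treat $G$-fixed points. The first claim holds levelwise, because the sources in \eqref{eq:nerve} are finite $G$-CW pairs.

Let $Z\subset U\subset Y$ be invariant, with $Z$ closed and $U$ open. We claim that the inclusion of $\cQ'=\cQ^G(Y\setminus Z,U\setminus Z)$ in $\cQ^G(Y,U)$ is a weak equivalence. As in the proof of Theorem A, consider the bisimplicial space of strings
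\[
(L_0,f)\to\dots\to(L_p,f)\to(K_0,f)\to\dots\to(K_q,f)
\]
with the $(L_i,f)$ in $\cQ'$. For fixed $p$, its augmentation to $N_p\cQ'$ has an extra degeneracy. For fixed $q$, apply Lemma~\ref{lem:cover} to each summand of $N_q\cQ^G(Y,U)$, with $\mathcal I=\cE^G/K_0$ and
\[
O_L=\{f\mid f(L)\cap Z=\varnothing,\ f(K_0\setminus\inte L)\subset U\}.
\]
For a given $f$, the set $f^{-1}(Y\setminus U)$ is a compact invariant subset of $\inte K_0$, disjoint from the closed set $f^{-1}(Z)$. It has arbitrarily small invariant neighborhoods which are compact manifolds, namely regular sublevel sets of invariant functions. So the $L$ with $f\in O_L$ form a cofiltered category. Both augmentations are therefore weak equivalences. They commute with the inclusion up to the homotopy given by the morphism $L_p\to K_0$, which proves the claim.

Apply the claim to the mapping cone of $A\subset Y$, with $Z$ the cone point and $U$ the complement of $Y$. The two pairs are then equivalent to $(Y,A)$ and $(Y/A,*)$.
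\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Let $I=[-1,1]$. Lemma~\ref{lem:excision} gives $\cD(S^1)^G\simeq B\cQ^G(I,\partial I)$. The components of the mapping spaces in the nerve of $\cQ^G(I,\partial I)$ are convex. So this nerve is levelwise equivalent to that of a discrete category $\hat\cO$. An object of $\hat\cO$ is a thickened $G$-manifold $K$ with an invariant locally constant sign on $\partial K$. A morphism is a morphism $K\to K'$ together with such a sign on $K'\setminus\inte K$, extending those on $\partial K$ and $\partial K'$. Define $\cO$ in the same way without thickenings.

We apply Theorem A to $\hat\cO\to\cO$. Given $W\in\cO$, choose a thickening and an invariant metric. Consider a finite subcomplex of the nerve of the comma category over $W$. From each of its vertices $K\subset W$ remove the open $\epsilon$-neighborhood of $\partial K$, and give the removed collars the signs of $\partial K$. For small $\epsilon$ the result $K^\epsilon$ is a submanifold, thickened by $\inte W$. This construction is compatible with the finitely many morphisms involved. The morphisms $K\leftarrow K^\epsilon\to W$ then contract the subcomplex.

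Finally, the diagonal of an $n\times n$ grid in $\cC$ is a string $K_0\to\dots\to K_n$ in $\cO$, where horizontal complements have sign $+$ and vertical ones have sign $-$. The grid is recovered as
\[
M_{ij}=K_0\cup(K_i\setminus\inte K_0)^+\cup(K_j\setminus\inte K_0)^- .
\]
This is an equivalence between the groupoids of grids and of strings, natural in $[n]$. Hence $B\cC\simeq B\cO$.
\end{proof}

\section{Delooping}\label{sec:deloop}

This section proves Proposition~\ref{prop:deloop}. We first show that gluing on a cobordism is a homology equivalence, and deduce that $\cD$ takes cofiber sequences to fiber sequences. This gives a homotopy sheaf on the compact invariant subsets of $V$, which we compare with a mapping space by scanning.

\subsection{Gluing cobordisms}

In this subsection $A$ is a based $G$-space with $A^H$ path connected for all $H\leq G$.

\begin{defn}
A \emph{wall} is a pair $x=(N,f)$ of a closed $(d-1)$-dimensional $G$-manifold and an equivariant map $f\colon N\to A$. A \emph{cobordism} $c\colon x\leadsto x'$ consists of the following data.
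\begin{enumerate}
\item A thickened $G$-manifold $W$ with $\partial W=N\sqcup N'\sqcup\partial_0W$.
\item Equivariant identifications of the germs of $\hat W$ along $N$ and $N'$ with those of $N\times\R$ and $N'\times\R$. The direction $\R$ points into $W$ at $N$ and out of $W$ at $N'$.
\item An equivariant map $g\colon W\to A$ which extends $f$ and $f'$ and sends $\partial_0W$ to the base point.
\end{enumerate}
A morphism of cobordisms is a morphism in $\cE^G$ which respects the germs in (2) and along which $g$ is extended by the base point. Let $\cN(x)$ be the classifying space of the topological category of cobordisms $x\leadsto\varnothing$.
\end{defn}

Thus $\cN(x)$ is the homotopy colimit, over a discrete category of manifolds $W$, of the spaces of maps $g$. In particular $\cN(\varnothing)\simeq B\cQ^G(A,*)$.

Gluing on $c\colon x\leadsto x'$ defines a map $c^*\colon\cN(x')\to\cN(x)$, compatibly with composition up to homotopy. The homotopy class of $c^*$ is unchanged by a homotopy of $g$ relative to $\partial W$. It is also unchanged along a morphism of cobordisms, which induces a natural transformation.

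\begin{lemma}\label{lem:cylinder}
Let $e_t\colon x\leadsto x$ be the cylinder $N\times[0,t]$, $t>0$, mapped to $A$ through $N$. Then $e_t^*$ induces the identity on $H_*(\cN(x);\Z)$.
\end{lemma}

\begin{proof}
All the $e_t$ are isomorphic, by diffeomorphisms of intervals which are translations near the ends. The composite of $e_s$ and $e_t$ is $e_{s+t}$. So the cylinders induce one and the same idempotent on homology, and it suffices to show that this idempotent is surjective.

A homology class is supported over a finite subcomplex of the nerve of the indexing category. Choose $t$ so small that, for all vertices $W$ of this subcomplex, the germs of $N\times\R$ are represented by embeddings of $N\times[-2t,2t]$ which commute with its edges. Removing $N\times[0,t)$ from each $W$ maps the subcomplex to the nerve of the indexing category, and gluing $e_t$ back recovers the inclusion up to isomorphism. On the spaces of maps, this gluing is the inclusion of those $g$ which factor through $N$ on $N\times[0,t]$. That inclusion is a homotopy equivalence. Hence the class is in the image of $e_t^*$.
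\end{proof}

\begin{lemma}\label{lem:glue}
If $c$ has $\partial_0W=\varnothing$, then $c^*$ is a homology equivalence.
\end{lemma}

\begin{proof}
We first show that $c^*\simeq c'^*$ when two such cobordisms $c$ and $c'$ are equivariantly bordant over $A$, relative to their walls. By equivariant Morse theory \cite{Was}, we may assume that the bordism is the trace of one surgery. It is then obtained from $W\times[0,1]$ by attaching a handle $G\times_H(D(V_1)\times D(V_2))$ along
\[
T=G\times_H(S(V_1)\times D(V_2))\subset\inte W,
\]
where $V_1$ and $V_2$ are $H$-representations. The handle deformation retracts onto an orbit $G/H$, and $A^H$ is path connected. So after a homotopy relative to the walls, the map to $A$ sends the whole handle to the base point.

Let $c_0$ be obtained from $c$ by removing the open tube of half the radius of $T$, with the new boundary counted as $\partial_0$. There are morphisms of cobordisms $c\leftarrow c_0\to c'$. Therefore $c^*\simeq c_0^*\simeq c'^*$.

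Now let $\bar c\colon x'\leadsto x$ be the mirror image of $c$. The manifold $W\times[0,1]$, mapped to $A$ through $W$, shows that both composites of $c$ and $\bar c$ are bordant to cylinders. By Lemma~\ref{lem:cylinder}, $\bar c^*$ is inverse to $c^*$ on homology.
\end{proof}

\subsection{Homotopy sheaves}

We recall the following criterion (\cite[Proposition 4]{MS}, see also \cite[Section 6]{ERW}). Let $E_\bullet\to B_\bullet$ be a map of simplicial spaces such that all face maps induce homology equivalences between its levelwise homotopy fibers. Then each homotopy fiber of $E_0\to B_0$ maps by a homology equivalence to the corresponding homotopy fiber of $\|E_\bullet\|\to\|B_\bullet\|$. Our degeneracies are inclusions of summands, so thick and thin realizations agree.

\begin{proposition}\label{prop:exact}
Let $A\subset Y$ be a cofibration of based $G$-spaces, with all $A^H$ path connected. Then $\cD(A)\to\cD(Y)\to\cD(Y/A)$ is a homotopy fiber sequence on $H$-fixed points for all $H\leq G$.
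\end{proposition}

\begin{proof}
It suffices to treat $H=G$. By Lemma~\ref{lem:excision}, we must show that
\begin{equation}\label{eq:cart}
\begin{tikzcd}
B\cQ^G(A,*)\ar[r]\ar[d]&B\cQ^G(Y,*)\ar[d]\\
B\cQ^G(A,A)\ar[r]&B\cQ^G(Y,A)
\end{tikzcd}
\end{equation}
is homotopy cartesian. Passing to a mapping cylinder, we may replace $(Y,A)$ by an equivalent pair with $A$ open.

Let $E_{p,q}$ be the space of strings
\[
K_0\to\dots\to K_p\to M_0\to\dots\to M_q
\]
in $\cE^G$ with $K_p\subset\inte M_0$, together with an equivariant map $f\colon(M_0,\partial M_0)\to(Y,*)$ such that $f(M_0\setminus\inte K_0)\subset A$. For fixed $M_0$ and $f$, the possible $K$ are the compact invariant manifold neighborhoods of $f^{-1}(Y\setminus A)$ in $\inte M_0$. They form a cofiltered category. By Lemma~\ref{lem:cover}, the augmentation $|E_{\bullet,\bullet}|\to B\cQ^G(Y,*)$ is a weak equivalence. The homotopy given by $K_p\to M_0$ identifies the right-hand map of \eqref{eq:cart} with the other augmentation $|E_{\bullet,\bullet}|\to B\cQ^G(Y,A)$.

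The maps $E_{p,q}\to N_p\cQ^G(Y,A)$ are Serre fibrations, because $\partial K_p$ has a collar in $M_0\setminus\inte K_p$ disjoint from $\partial M_0$. Homotopy colimits over a fixed base commute with homotopy fibers. So the homotopy fiber of $|E_{p,\bullet}|\to N_p\cQ^G(Y,A)$ at $(K_\bullet,f)$ is $\cN(\partial K_p,f)$, where we choose a tubular neighborhood of $\partial K_p$ and send $M$ to $M\setminus\inte K_p$.

Only the last face map changes this fiber. If $K_{p-1}\subset\inte K_p$, it acts by gluing on the cobordism $K_p\setminus\inte K_{p-1}$, which is a homology equivalence by Lemma~\ref{lem:glue}. In general, enlarge $K_p$ by a collar inside its thickening to obtain $K'$, and extend $f$ by retracting the collar. The previous case applies to $K_{p-1}\to K'$ and to $K_p\to K'$, and so the conclusion holds for $K_{p-1}\to K_p$.

Apply the criterion at the empty manifold. It shows that the map from $\cN(\varnothing)\simeq B\cQ^G(A,*)$ to the homotopy pullback of \eqref{eq:cart} is a homology equivalence. Disjoint union makes \eqref{eq:cart} a square of $E_\infty$-spaces, so this is a map of $E_\infty$-spaces.

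Its source is grouplike. Indeed, any $K$ embeds in its double, so every component contains a closed manifold, and translation by a closed manifold is bijective on $\pi_0$ by Lemma~\ref{lem:glue}. The target has the same $\pi_0$, so it is grouplike too. All components of both spaces are therefore simple, and the homology equivalence is a weak equivalence.
\end{proof}

Put $X(Z)=\cD(Z\wedge S^1)$. The fixed sets of a suspension are path connected, so $X$ takes every cofiber sequence to a fiber sequence. It follows that the spaces $X(\Sigma^nZ)^H$ form an $\Omega$-spectrum, and that this spectrum-valued functor of $Z$ preserves cofiber sequences. Hence $X$ takes homotopy pushouts to homotopy pullbacks.

\begin{defn}
For a compact invariant subset $P\subset V$, let $Z_P$ be the mapping cone of $(V\setminus P)_+\to V_+$, and put $\cF(P)=X(Z_P)$. An inclusion $P'\subset P$ induces a restriction map $\cF(P)\to\cF(P')$.
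\end{defn}

\begin{coro}\label{cor:sheaf}
For compact invariant $P,P'\subset V$, the square
\[
\begin{tikzcd}
\cF(P\cup P')\ar[r]\ar[d]&\cF(P)\ar[d]\\
\cF(P')\ar[r]&\cF(P\cap P')
\end{tikzcd}
\]
is homotopy cartesian on all fixed points.
\end{coro}

\begin{proof}
The four complements are two open sets, their intersection and their union. So the four mapping cones form a homotopy pushout.
\end{proof}

\subsection{Scanning}

For $v\in P$, translation by $-v$ gives a map $Z_P\to Z_{\{0\}}$. These maps assemble to an equivariant map $P_+\wedge Z_P\to Z_{\{0\}}$. It induces the \emph{scanning map}
\[
\sigma_P\colon\cF(P)\to\Map\big(P,\cF(\{0\})\big),
\]
which commutes strictly with restriction. We study it first for finite sets.

\begin{lemma}\label{lem:wirth}
For a finite $G$-set $S$ and a based $G$-space $Y$, the projections $\mathrm{pr}_s\colon S_+\wedge Y\to Y$ induce an equivariant equivalence $\cD(S_+\wedge Y)\to\Map(S,\cD(Y))$.
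\end{lemma}

\begin{proof}
Again we treat $G$-fixed points. By Lemma~\ref{lem:excision}, we may replace the source by $B\cQ^G(S\times Y,S\times *)$. An object $(K,f)$ splits as a disjoint union of manifolds $K_s=f^{-1}(s\times Y)$. This gives an equivalence of topological categories
\[
\cQ^G(S\times Y,S\times *)\simeq\prod_s\cQ^{G_s}(Y,*),
\]
where $s$ runs through orbit representatives. The $s$th component of the map in the statement sends $(K,f)$ to $(K,\mathrm{pr}_sf)$. The inclusions $K_s\subset K$ are a natural transformation from the equivalence to this map.
\end{proof}

Call an invariant subset of $V$ \emph{elementary} if it is a finite disjoint union of compact convex sets.

\begin{lemma}\label{lem:unions}
If $P$ is a finite union of elementary sets, then $\sigma_P$ is an equivariant equivalence.
\end{lemma}

\begin{proof}
Suppose first that $P=S$ is finite. Let $B$ be a small open ball about $0$, and let $Z'$ be the mapping cone of $(B\setminus 0)_+\to B_+$. By excision, the inclusion $Z'\to Z_{\{0\}}$ and the translation map $S_+\wedge Z'\to Z_S$ are equivariant equivalences. Consider the composite
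\[
S_+\wedge S_+\wedge Z'\to S_+\wedge Z_S\to Z_{\{0\}}.
\]
On the diagonal summands it is the inclusion. The other summands land in the cone on $V\setminus 0$, which is equivariantly contractible. So $\sigma_S$ is identified up to homotopy with the map of Lemma~\ref{lem:wirth}.

Next let $P$ be elementary, and let $S$ consist of the point nearest to the origin in each convex piece. Then $S\subset P$ is an equivariant homotopy equivalence. The set $P^H$ is a disjoint union of compact convex sets, each containing one point of $S^H$. Excision and radial retraction in $V^H$ show that $Z_P\to Z_S$ is a weak equivalence on $H$-fixed points. So this case reduces to the previous one.

An intersection of two elementary sets is elementary. The general case therefore follows from Corollary~\ref{cor:sheaf} and the corresponding property of mapping spaces, by induction on the number of elementary sets. For the mapping spaces, note that all sets involved are finite unions of convex sets and have, by the nerve theorem on each fixed set, the expected homotopy pushout decompositions.
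\end{proof}

In what follows all convex pieces, apart from the unit disc itself, are polytopes. The inclusions in the induction are then inclusions of finite $G$-complexes.

\begin{lemma}\label{lem:sphere}
The scanning map is an equivariant equivalence for the unit sphere $S(V)$.
\end{lemma}

\begin{proof}
Let $R=\{v\mid \frac12\leq|v|\leq\frac32\}$. Each $v\in S(V)$ has a neighborhood in $R$ which is a $G_v$-invariant convex polytope, so small that its translates are disjoint or equal. The orbit of such a polytope is elementary. By compactness, finitely many of these orbits have a union $P$ with $S(V)\subset P\subset R$.

Restriction from $R$ to $S(V)$ is an equivariant equivalence on both the source and the target of the scanning map, by radial retraction. It factors through $P$. So $\sigma_{S(V)}$ is a retract up to homotopy of $\sigma_P$, and Lemma~\ref{lem:unions} applies.
\end{proof}

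\subsection{Finishing the proof}

\begin{proof}[Proof of Proposition~\ref{prop:deloop}]
The closed unit disc $D(V)$ is elementary. So both horizontal maps in
\[
\begin{tikzcd}
\cF(D(V))\ar[r,"\sigma"]\ar[d]&\Map\big(D(V),X(Z_{\{0\}})\big)\ar[d]\\
\cF(S(V))\ar[r,"\sigma"]&\Map\big(S(V),X(Z_{\{0\}})\big)
\end{tikzcd}
\]
are equivariant equivalences, and hence so is the map of vertical homotopy fibers.

The complement of $S(V)$ is the disjoint union of the complement of $D(V)$ and an open disc. So the origin defines a homotopy cofiber sequence $S^0\to Z_{D(V)}\to Z_{S(V)}$, and the left homotopy fiber is $X(S^0)$. The right homotopy fiber is $\Map_*(C,X(Z_{\{0\}}))$, where $C\cong S^V$ is the mapping cone of $S(V)_+\to D(V)_+$. By the definition of $\sigma$, the map between them is adjoint to
\[
C\wedge X(S^0)\to X(C)\to X(Z_{\{0\}}).
\]
Here the second arrow is induced by the map $C\to Z_{\{0\}}$ given by $v\mapsto-v$, which is an equivariant homotopy equivalence. It follows that $X(S^0)\to\Omega^VX(S^V)$ is an equivariant equivalence.
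\end{proof}

\begin{rmrk}\label{rem:loop}
The equivalences in Proposition~\ref{prop:first} respect disjoint union. The deloopings $\cD(S^n)^G\simeq\Omega\cD(S^{n+1})^G$ come from the squares \eqref{eq:cart} of $E_\infty$-spaces. So the infinite loop structure on $B\cC$ given by Theorem~\ref{thm:flat} agrees with the one given by disjoint union.
\end{rmrk}

\section{Spaces of manifolds and Haefliger spaces}\label{sec:thom}

It remains to identify the spectrum $\mathbf D$.

\begin{proof}[Proof of Proposition~\ref{prop:thom}]
For $K\in\cE$ define
\[
\alpha_K\colon\Emb(\R^d,\inte K)_+\wedge_{O(d)}\mathcal J(\R^d,V)\to\Map_*(K/\partial K,S^V)
\]
by sending $(e,\lambda,v)$ to the map which takes $e(y)$ to $\lambda(y)+v$ and all other points to $\infty$. This is a map of orthogonal spectra in $V$. It is strictly natural in $K$ and compatible with the action of $G$. On based homotopy colimits it gives a map $MT\Gamma_d\to\mathbf D$.

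Suppose that $K$ is fixed by $H$. Choose an invariant complete metric on $\inte K$. Rescaled exponential maps give an $(H\times O(d))$-equivalence from the orthonormal frame bundle to $\Emb(\R^d,\inte K)$. Under this equivalence $\alpha_K$ becomes the duality map
\[
K^{-TK}\to F(K/\partial K,\mathbb S),
\]
which is an equivalence of genuine $H$-spectra by equivariant Atiyah duality \cite[III.5]{LMS}.

In simplicial degree $p$, the map of homotopy colimits is a wedge, over the orbits of strings $K_0\to\dots\to K_p$, of the maps $G_+\wedge_H\alpha_{K_0}$. Here $H$ is the stabilizer of the string. These maps are stable equivalences. The degeneracies are inclusions of wedge summands, so the realization is a stable equivalence too.
\end{proof}

Let $\Gamma_d^H$ be the \'etale groupoid whose objects are the $H$-fixed points of $d$-dimensional $H$-manifolds without boundary, and whose morphisms are germs of equivariant diffeomorphisms. For trivial $H$ this is Haefliger's groupoid $\Gamma_d$, up to Morita equivalence.

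\begin{lemma}\label{lem:haefliger}
There are weak equivalences $(\Theta/O(d))^H\simeq B\Gamma_d^H$, under which the canonical bundle corresponds to the normal bundle.
\end{lemma}

\begin{proof}
This is the argument of \cite{Seg78}. Evaluation at $0$ identifies the left side with $\hocolim_{K\in\cE^H}(\inte K)^H$, the classifying space of the category of pairs $(K,x)$ with $x\in(\inte K)^H$. Choose the model of $\Gamma_d^H$ with the same objects. Taking germs at $x$ is a functor to $\Gamma_d^H$, compatible with the tangent bundles.

Form the bisimplicial space from the proof of Theorem A for this functor. One augmentation has an extra degeneracy. For fixed $q$, the other is a simplicial space \'etale over $N_q\Gamma_d^H$. Its stalks are the nerves of the categories of pairs $(K,x)$ equipped with an isomorphism to a given germ. These categories are cofiltered, by small invariant discs. A simplicial \'etale space with contractible stalks has realization weakly equivalent to its base \cite[Appendix]{Seg78}, which finishes the proof.
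\end{proof}

\section{Bundles and tangential structures}\label{sec:bundles}

We now prove Theorem~\ref{thm:top}. In \cite{MRS}, a parametrized tangential structure $\theta$ consists of a space $B$, a fibration over $B$, and a rank $d$ vector bundle $\xi$ on its total space. A $\theta$-manifold is a numerable bundle of compact $d$-manifolds over $B$, with a bundle map over $B$ from its vertical tangent bundle to $\xi$. An SK-embedding of $\theta$-manifolds is a fiberwise SK-embedding which respects this structure and for which the kept part of the boundary is open.

Pulling $\theta$ back to $B\times\Delta^n$ gives a simplicial double category $\cM_\Delta$, and $K^\square_\Delta=\Omega B\cM_\Delta$. For $G$-manifolds, we use bundles of $G$-manifolds over $\Delta^n$. Define $\cC_\Delta$ and $\cC^f_\Delta$ as in Definition~\ref{def:C}, with labels that are locally constant on the boundary bundle.

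Lemmas~\ref{lem:free} and~\ref{lem:pushout}, and the second part of Lemma~\ref{lem:objects}, hold in each degree $n$. Their proofs only restrict manifolds to small collars. Tangential structures restrict, numerable bundles have fiberwise collars, and one lets $\epsilon$ be a positive continuous function on the base. After realization in $n$ we obtain
\begin{equation}\label{eq:thick}
B\cC^f_\Delta\xrightarrow{\ \simeq\ }B\cM_\Delta,
\end{equation}
together with the analogue of the cofiber sequence \eqref{eq:cofiber}.

Let $\Cob$ and $\Cobf$ be the usual categories of embedded cobordisms of positive length, without and with free boundary, and with the given structure or group action. A string of $q+1+p$ composable morphisms is a manifold $W$ with cutting levels
\[
a_q<\dots<a_0<b_0<\dots<b_p.
\]
The parts $W_{[a_j,b_i]}$ between these levels form a grid. This defines a map from the bi-semisimplicial space $N_{q+1+p}\Cobf$ to the grids of $\cC^f_\Delta$.

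The source has realization weakly equivalent to $B\Cobf$. Indeed, realizing in $q$ gives a space over $N_p\Cobf$ whose homotopy fibers are classifying spaces of over-categories. These are contractible because cylinders are weak units \cite[Section 3]{ERW}. We therefore have maps
\[
B\Cobf\to B\cC^f_\Delta\to B\cM_\Delta .
\]
The composite takes a cobordism to its grid of subcobordisms, and its loop map is the comparison map of Theorem~\ref{thm:top}. In a model with identity morphisms one also adds a small collar to each $W_{[a_j,b_i]}$, which does not change the homotopy class.

\begin{lemma}\label{lem:models}
The maps $B\Cobf\to B\cC^f_\Delta$ and $B\Cob\to B\cC_\Delta$ are weak equivalences.
\end{lemma}

\begin{proof}
The two cases have the same proof. We use groupoids of grids throughout. Call a horizontal morphism \emph{strict} if it covers all of $\partial_+$, and a vertical morphism strict if it covers all of $\partial_-$.

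A $p\times q$ grid of strict morphisms is the same as a manifold cut into $q+1+p$ consecutive cobordisms. A point of $N_{q+1+p}\Cobf$ specifies in addition the lengths, product structures near the cuts, and an embedding in an infinite-dimensional Euclidean space, which in the equivariant case is a complete $G$-universe. These choices form a contractible space. So $N_{q+1+p}\Cobf$ is weakly equivalent to the realization of the simplicial groupoid of strict grids.

It remains to compare strict grids with all grids. Fix $n$, $q$ and the length of a chain of isomorphisms. The semisimplicial set of strings of strict horizontal morphisms has the realization of the category of such morphisms with identities freely adjoined. Apply Theorem A to the functor from this category to the category of all horizontal morphisms. Over a vertical string $M_\bullet$, the objects $M_\bullet(\partial_-M_0,\epsilon)$, with inner end labelled $+$, map by the strict morphisms \eqref{eq:lower} to any finite diagram in the comma category. So the comma category is cofiltered, and we may restrict to strict horizontal morphisms. The same argument with the signs interchanged allows us to restrict to strict vertical morphisms as well.
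\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
The first statement follows from \eqref{eq:thick} and Lemma~\ref{lem:models}.

For the second, bundles over $\Delta^n$ are trivial. So the proof of Lemma~\ref{lem:objects} applies in each degree, with $\Germ^G(N)$ replaced by the group of $\Delta^n$-families of germs. The resulting simplicial group is weakly equivalent to $\Diff^G(N)$, by restriction to $N$, because the space of invariant collars is contractible. The cofiber sequence \eqref{eq:cofiber} therefore gives a homotopy fiber sequence
\[
K^\square_\Delta(\cM_d^G)\to Q_+\Big(\coprod_NB\Diff^G(N)\Big)\to B\Cob .
\]
Its last map is the infinite loop map extending the inclusion of objects. Finally, $B\Cob\simeq(\Omega^{\infty-1}MTO_d)^G$ by \cite[Theorem 1.1]{GS}. The oriented version is in \cite[Section 6]{GS}.
\end{proof}

\section{Examples and applications}\label{sec:examples}

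In this section $G$ is trivial and manifolds are oriented. We begin with the original, discrete, $K$-theory.

\begin{coro}
There is an isomorphism $\pi_1K^\square(\cM_1)\cong\Z/2\oplus\R^2$.
\end{coro}

\begin{proof}
There are two connected oriented $0$-manifolds. Both have the same group $\mathcal G$ of germs, that of diffeomorphisms of a half-line at its end point. We claim that $h\mapsto\log h'(0)$ is the abelianization of $\mathcal G$. Let $\mu(t)=2t$. If $h'(0)=1$, then $h\mu$ is smoothly conjugate to $\mu$ by Sternberg's linearization theorem \cite{Ste}, so $h$ is a commutator. Hence $\pi_1\KK\cC_0\cong(\Z/2\oplus\R)^2$.

The oriented Haefliger space $B\Gamma_1$ has trivial normal bundle and is $2$-connected \cite{Thu}. By Theorem~\ref{thm:flat}, Remark~\ref{rem:loop} and Lemma~\ref{lem:haefliger}, we have $\KK\cC\simeq\Sigma^\infty_+B\Gamma_1$. The two points generate $\pi_0\KK\cC\cong\Z$ and are inverse to each other. So the sphere summand of $\KK\cC_0$ given by either point maps to $\KK\cC$ by an isomorphism on $\pi_i$ for $i\leq2$. By the long exact sequence, $\pi_1K^\square(\cM_1)$ is isomorphic to the quotient of $(\Z/2\oplus\R)^2$ by one summand $\Z/2$.
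\end{proof}

\begin{coro}
There is a weak equivalence $K^\square_\Delta(\cM_2)\simeq\Omega^\infty MTSO_2\times Q_+(\mathbf{C}P^\infty)$.
\end{coro}

\begin{proof}
The only $N$ is the circle, and $B\Diff(S^1)\simeq BSO(2)=\mathbf{C}P^\infty$. The universal circle bundle bounds a disc bundle, so $B\Diff(S^1)\to B\Cob$ is homotopic to the constant map at $\varnothing$. The infinite loop map extending it is then null, and the fiber sequence of Theorem~\ref{thm:top} splits.
\end{proof}

Let $\Sigma_g$ be the closed surface of genus $g$. Let $\kappa_j=\pi_!(e^{j+1})\in H^{2j}(B\Diff(\Sigma_g);\Q)$ be the Miller--Morita--Mumford class.

\begin{coro}
The map
\[
\pi_nK^\square_\Delta(\cM_3)\otimes\Q\longrightarrow\bigoplus_{g\geq0}H_n(B\Diff(\Sigma_g);\Q)
\]
is injective for all $n$. It is bijective unless $n\equiv2\pmod 4$, and in that case its image is the kernel of $\kappa_{n/2}$.
\end{coro}

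\begin{proof}
The target is the $n$th rational homotopy group of the middle term in Theorem~\ref{thm:top}. By the Thom isomorphism,
\[
\pi_n(\Omega^{\infty-1}MTSO_3)\otimes\Q\cong H_{n+2}(BSO(3);\Q).
\]
This group vanishes unless $n=4i-2$, and then it is one-dimensional and detected by $p_1^i$. The equivalence of \cite{GMTW} is one of infinite loop spaces \cite{Ngu}, and on objects it is the Pontryagin--Thom map. So $p_1^i$ pulls back to $\pi_!(e^{2i})=\kappa_{2i-1}$. This class is non-zero for large $g$ \cite{Mil}. The last map of the fiber sequence is therefore surjective on all rational homotopy groups, and the long exact sequence gives the result.
\end{proof}

\end{document}
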